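\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\HC}{\mathcal H}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\EP}{\mathrm{EP}}

\begin{document}

\title{Standard filtrations and reciprocity for $(\fg,K)$--modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
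\maketitle

\begin{abstract}
We prove that the category of all $(\fg,K)$--modules of a connected linear reductive group has the structure that Bernstein, Gelfand and Gelfand found in the category $\mathcal O$. Each projective module $U(\fg)\otimes_{U(\fk)}\tau$ has a finite filtration whose layers come from flat families of Langlands standard modules. The multiplicities are $K$--multiplicities of tempered representations, and truncation by lowest $K$--types preserves all extension groups. It follows that every block of Harish-Chandra modules, singular or not, satisfies BGG reciprocity and is stratified by the Bruhat order. This is the structure predicted for one block by the Alexandru conjectures, with the Bruhat order replacing the order used there.
\end{abstract}

\section*{Introduction}

Much of the homological algebra of the category $\mathcal O$ comes from one theorem \cite{BGG2}: a projective object is filtered by Verma modules, and the multiplicities in the filtration are composition multiplicities of Verma modules. The problem considered here is whether the Harish-Chandra modules of a real reductive group behave in the same way, with Langlands' standard modules in the role of the Verma modules. For the generalized infinitesimal character of the trivial representation such a structure is predicted by the Alexandru conjectures of Fuser and Gaillard \cite{Fu,Ga}. Their weak form asks that the subcategories cut out by the initial segments of an order on the irreducible modules be extension full. Their strong form asks for standard filtrations over power series rings.

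We solve this problem for all connected linear reductive groups and for all infinitesimal characters at once. Order the $K$--types by Vogan's lambda norm, and let $\Delta(\sigma)$ be the largest quotient of $P(\sigma)=U(\fg)\otimes_{U(\fk)}\sigma$ that has no $K$--type smaller than $\sigma$. Suitable finite sums of these modules are flat families over skew group rings of polynomial rings (Theorem \ref{flat}), and the fibers are the Langlands standard modules (Proposition \ref{langlands}). The main result, Theorem \ref{main}, says that every $P(\tau)$ has a finite filtration by the $\Delta(\sigma)$, and that the modules without small $K$--types form an extension full subcategory. The number of times $\Delta(\sigma)$ occurs is the multiplicity of $\tau$ in the tempered representation with real infinitesimal character and lowest $K$--type $\sigma$ (Corollary \ref{reciprocity}). The consequences for modules of finite length are in Theorem \ref{blocks}.

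One point should be stated plainly. Fuser and Gaillard define their order by means of projective dimensions. We use the Bruhat order, that is, the order generated by the composition series of standard modules. We prove nothing about their order, so the literal form of their conjectures is not decided here. The choice matters: Coulembier and Mazorchuk \cite{CM} proved the weak conjecture for regular blocks of thick category $\mathcal O$ and of Harish-Chandra bimodules, and showed that it fails for singular blocks. With the Bruhat order no regularity is needed.

The filtration of a group algebra by lowest $K$--types is not new. Delorme \cite{D84,D05} determined the action of the Hecke algebra on the lowest $K$--types of a principal series and used it to prove the Paley--Wiener theorem. The analogous filtration of the reduced $C^*$--algebra is used in \cite{Af}. Those works describe the layers up to Morita equivalence. What is added here is the flatness of the layers and the fact that the filtration is homologically exact. At a regular infinitesimal character the orthogonality of standard and costandard modules can also be seen by localization, and we claim no priority for it. The formalism is that of stratified and affine highest weight categories \cite{CPS,Kl}.

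The proof has three steps. For the $K$--types of least possible norm, flatness follows from Delorme's theorem and from the freeness of $P(\sigma)$ over a polynomial subalgebra of $Z(\fg)$ \cite{HOW,W}. Next we show that a general $\Delta(\sigma)$ is cohomologically induced from such a projective module of a Levi subgroup. This step develops Vogan's treatment of lowest $K$--types \cite{V}. The way a polytope controls a Koszul complex in it is taken from the work of \v Spenko and Van den Bergh on quotient stacks \cite{SV}. Finally a duality argument produces the filtration. The convex geometry, the properties of the Bernstein functors and the facts about completions are collected in three appendices.

\section{The universal modules and the norm of a $K$--type}

Throughout, $G$ is a connected closed subgroup of $GL(n,\mathbb R)$ that is stable under transposition, $K=G\cap O(n)$, and $\fg=\fk\oplus\fp$ is the complexified Cartan decomposition. Inner products come from the trace form. We fix a maximal torus $T$ of $K$, with real Lie algebra $\ft_o$, and a system of positive roots for $\fk$, with half sum $\rho_{\fk}$. The Weyl group of $K$ is $W_K$.

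Let $\C$ be the category of all $(\fg,K)$--modules. Unless another category is indicated, $\Hom$ and $\Ext$ are taken in $\C$. A full abelian subcategory is \emph{extension full} if its Yoneda extension groups map bijectively onto those of the larger category. The $K$--finite dual of $V$ is $V^\vee$. If $F$ is a $K$--module then
\[
P(F)=U(\fg)\otimes_{U(\fk)}F
\]
is projective and $\Hom(P(F),V)=\Hom_K(F,V)$. The category $\C$ has finite global dimension, its finitely generated objects are Noetherian, and
\begin{equation}\label{dual}
\Ext^n(V_1,V_2^\vee)\cong\Ext^n(V_2,V_1^\vee).
\end{equation}
See \cite{KV} for these facts.

Let $H$ be the Hecke algebra of $K$--finite distributions on $G$ supported in $K$, so that $\C$ is the category of nondegenerate $H$--modules. For each $\sigma\in\hat K$ choose a primitive idempotent $e_\sigma$ of type $\sigma$ among the $K$--finite measures on $K$. Then $He_\sigma\cong P(\sigma)$ and $e_\sigma V\cong\Hom_K(\sigma,V)$. Inversion in $G$ gives an anti-automorphism $t$ of $H$, and $t(e_\sigma)$ is a possible choice of $e_{\sigma^*}$.

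\begin{theorem}[{\cite{HOW}, \cite[Theorem 2.3]{W}}]\label{free}
There is a polynomial subalgebra $\mathbf D$ of $Z(\fg)$ such that $e_\tau He_\sigma$ is a finitely generated free $\mathbf D$--module for all $\sigma,\tau\in\hat K$.
\end{theorem}

The references deduce from the Kostant--Rallis theorem that multiplication gives $U(\fg)\cong U_0\otimes\mathbf D\otimes U(\fk)$, where $U_0$ is a $K$--module with finite multiplicities. Thus $P(\sigma)\cong U_0\otimes\mathbf D\otimes\sigma$, which is the form stated.

Let $\beta$ run over the weights of $T$ on $\fp$, counted with multiplicity, and set
\[
\Omega=\Big\{\sum_\beta c_\beta\beta\ \Big|\ 0\le c_\beta\le\tfrac12\Big\}\subset i\ft_o^* .
\]
For $\xi\in i\ft_o^*$ define $\lambda(\xi)$ by the condition that $\xi-\lambda(\xi)$ is the point of $\Omega$ nearest to $\xi$. If $\sigma\in\hat K$ has highest weight $\mu$ put
\[
\lambda(\sigma)=\lambda(\mu+\rho_{\fk}),\qquad\Vert\sigma\Vert=|\lambda(\sigma)|.
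\]
By Appendix \ref{convex}, $\lambda(\sigma)$ is dominant, $\Vert\sigma^*\Vert=\Vert\sigma\Vert$, and $\Vert\sigma\Vert$ is Vogan's lambda norm. Only finitely many $K$--types have norm below a given bound. Let $r_0<r_1<\cdots$ be the values of the norm, and let $\Lambda$ be the set of all $\lambda(\sigma)$.

Let $J_r$ be the two-sided ideal of $H$ generated by the $e_\sigma$ with $\Vert\sigma\Vert<r$, and put $H_r=H/J_r$. The $H_r$--modules form the subcategory $\C_r$ of modules with no $K$--type of norm less than $r$. It is closed under subquotients, extensions and $V\mapsto V^\vee$.

\begin{definition}
If $\lambda\in\Lambda$ and $r=|\lambda|$ set
\[
e_\lambda=\sum_{\lambda(\sigma)=\lambda}e_\sigma,\qquad\Delta_\lambda=H_re_\lambda,\qquad B_\lambda=e_\lambda H_re_\lambda .
\]
If $\lambda(\sigma)=\lambda$ set $\Delta(\sigma)=H_re_\sigma$.
\end{definition}

Thus $\Delta_\lambda$ is the direct sum of these $\Delta(\sigma)$, and $B_\lambda$ is its algebra of endomorphisms, acting on the right. Also
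\begin{equation}\label{represent}
\Hom(\Delta(\sigma),V)=\Hom_K(\sigma,V)\quad\text{for }V\in\C_{\Vert\sigma\Vert}.
\end{equation}

\section{Central parameters}

We call an algebra \emph{elementary} if it is a finite product of skew group rings $S\rtimes R$, where $S$ is a polynomial ring over $\mathbb C$ and $R$ is a finite abelian group acting faithfully and linearly on $S$. The primitive idempotents of the group algebras $\mathbb C[R]$ will be called its \emph{basic idempotents}.

An elementary algebra $B$ is Noetherian and finite over its center. By averaging over $R$, a module over $S\rtimes R$ is projective if it is projective over $S$; in particular $B$ has finite global dimension. Equivariant vector bundles over a representation of a finite abelian group are trivial \cite{MMP}. Hence every finitely generated projective left $B$--module is a direct sum of modules $B\varepsilon$ with $\varepsilon$ basic.

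Let $MAN$ be a minimal parabolic subgroup of $G$ and let $W$ be the Weyl group of $\fa$. For $\delta\in\hat M$ and $\nu\in\fa^*$ let $I(\delta,\nu)$ be the normalized principal series, in the compact picture. Let $A(\delta)$ be the set of its $K$--types of least norm and let $W_\delta$ be the stabilizer of $\delta$ in $W$. We need the following results of Vogan \cite[\S\S4.3, 6.5, 6.6]{V} and Delorme \cite{D84}; see also \cite[\S1]{D05}.

\begin{theorem}\label{VD}
1. The elements of $A(\delta)$ are the lowest $K$--types of $I(\delta,\nu)$, and they have multiplicity one. If $A(\delta)$ meets $A(\delta')$ then $\delta'\in W\delta$.

2. There are a normal subgroup $W_\delta^0$ of $W_\delta$ generated by reflections, with abelian quotient $R_\delta$, and a bijection $\sigma\mapsto\chi_\sigma$ of $A(\delta)$ onto $\hat R_\delta$, with the following property. For $\sigma,\sigma'\in A(\delta)$, the functions of $\nu$ by which the elements of $e_{\sigma'}He_\sigma$ map the line $e_\sigma I(\delta,\nu)$ to the line $e_{\sigma'}I(\delta,\nu)$ are exactly the elements of $S(\fa)^{W_\delta^0}$ that transform under $R_\delta$ by $\chi_{\sigma'}\chi_\sigma^{-1}$.
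\end{theorem}

Say that an element of $i\ft_o^*$ is \emph{central} if it is orthogonal to all weights of $T$ on $\fg$.

\begin{proposition}\label{central}
Let $\lambda\in\Lambda$ be central. Then $\Delta_\lambda=He_\lambda$. The algebra $B_\lambda$ is a product of algebras $S(\fa)^{W_\delta^0}\rtimes R_\delta$. It is elementary, with basic idempotents the $e_\sigma$ for which $\lambda(\sigma)=\lambda$. The right $B_\lambda$--module $\Delta_\lambda$ is projective.
\end{proposition}

\begin{proof}
Both $\Omega$ and $\rho_{\fk}$ are orthogonal to the central elements. So for any $\tau\in\hat K$ the central component of $\lambda(\tau)$ equals that of every weight of $\tau$. If this component is $\lambda$, then $\Vert\tau\Vert\ge|\lambda|$, with equality only if $\lambda(\tau)=\lambda$. This applies to all $K$--types of $He_\lambda$, so $He_\lambda=\Delta_\lambda$.

Put $\mathcal A=\{\sigma\mid\lambda(\sigma)=\lambda\}$. The same remark applies to all $K$--types of a principal series $I(\delta,\nu)$ that contains a member of $\mathcal A$. For such $\delta$, the members of $\mathcal A$ that occur are therefore exactly those of $A(\delta)$. Every $K$--type occurs in some principal series. By Theorem \ref{VD}, $\mathcal A$ is a disjoint union of sets $A(\delta_i)$, and a member of $A(\delta_i)$ occurs in $I(\delta,\nu)$ only for $\delta\in W\delta_i$.

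An element of $H$ that acts by zero in every principal series is zero. Indeed, it acts by zero in every irreducible finite dimensional representation. So it annihilates all polynomials in the matrix entries, and it is a distribution with compact support. Also $I(w\delta,w\nu)\cong I(\delta,\nu)$ for a Zariski dense set of $\nu$. Hence $B_\lambda$ acts faithfully on the families $e_\lambda I(\delta_i,\cdot)$, and $e_{\sigma'}He_\sigma=0$ if $\sigma$ and $\sigma'$ lie in different $A(\delta_i)$.

Theorem \ref{VD} now identifies $B_\lambda$ with the product of the algebras $S_i\rtimes R_{\delta_i}$, where $S_i=S(\fa)^{W^0_{\delta_i}}$, and it identifies the $e_\sigma$ with the basic idempotents. By Chevalley's theorem $S_i$ is a polynomial ring, and it has generators spanning an $R_{\delta_i}$--stable space.

It remains to prove that the right $B_\lambda$--module $e_\tau He_\lambda$ is projective for each $\tau$. Let $Y$ be its component over the $i$-th factor. The algebra $\mathbf D$ acts through the center $S(\fa)^{W_{\delta_i}}$ of that factor. By Theorem \ref{free}, both $Y$ and the factor itself are finitely generated free $\mathbf D$--modules. So $S_i$ is a finite extension of $\mathbf D$. If a maximal ideal $\mathfrak n$ of $S_i$ lies over a maximal ideal of $\mathbf D$, then the standard generators of the latter form a $Y$--regular sequence in $\mathfrak n$ of length $\dim S_i$. By the Auslander--Buchsbaum formula $Y$ is projective over $S_i$, hence over $S_i\rtimes R_{\delta_i}$.
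\end{proof}

\section{Induction of the universal modules}

Fix $\lambda\in\Lambda$ and put $r=|\lambda|$. Let $\fl$, $\fu$, $\bar\fu$ be the sums of the $T$--weight spaces of $\fg$ whose weights have zero, positive and negative inner product with $\lambda$, respectively. Set $\bar\fq=\fl\oplus\bar\fu$ and $s=\dim(\fu\cap\fk)$. The centralizer $L$ of $\lambda$ in $G$ is a group of the same kind as $G$, with maximal compact subgroup $K_L=K\cap L$. Objects attached to $L$ carry a superscript $L$.

We write $\rho(\cdot)$ for the half sum of the weights of a $T$--module. Since $2\rho(\fu)$ is the restriction of a character of $\fl$, the element
\[
\zeta=\lambda+\rho(\fu)
\]
is central for $L$. We identify a $K_L$--type with its highest weight $\eta$, and put
\[
\xi(\eta)=\eta+\rho_{\fk}-2\rho(\fu\cap\fk).
\]

\begin{lemma}\label{bijection}
We have $\lambda^L(\eta)=\zeta$ if and only if $\lambda(\xi(\eta))=\lambda$. In that case $\xi(\eta)=\mu+\rho_{\fk}$, with $\mu$ the highest weight of a $K$--type $\sigma$. This gives a bijection $\sigma\mapsto\sigma_L=\eta$ from $\{\sigma\mid\lambda(\sigma)=\lambda\}$ onto $\{\eta\mid\lambda^L(\eta)=\zeta\}$.
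\end{lemma}

\begin{proof}
By Lemma \ref{faces}(3) for $L$, the first condition says that $\eta+\rho_{\fl\cap\fk}\in\zeta+\Omega^L$. This is equivalent to $\xi(\eta)\in\lambda+\rho(\fu\cap\fp)+\Omega^L$, which is the second condition by Lemma \ref{faces}(3) for $G$. If it holds, then $\xi(\eta)$ is positive on the roots of $\fu\cap\fk$ by Lemma \ref{faces}(2). It is always positive on the positive roots of $\fl\cap\fk$. So the integral weight $\xi(\eta)-\rho_{\fk}$ is dominant.
\end{proof}

If $X$ is an $(\fl,K_L)$--module, let $\bar\fu$ act on it by zero and set
\[
\mathcal M(X)=U(\fg)\otimes_{U(\bar\fq)}X,\qquad\Phi_j(X)=\Pi_j\mathcal M(X),
\]
where the $\Pi_j$ are the Bernstein functors (Appendix \ref{bernstein}). Say that $X$ has \emph{level} $\zeta$ if $\langle\gamma,\lambda\rangle=\langle\zeta,\lambda\rangle$ for every weight $\gamma$ of $T$ on $X$. The modules $P^L(\sigma_L)$ with $\lambda(\sigma)=\lambda$ have level $\zeta$.

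\begin{lemma}\label{ktypes}
Let $X$ have level $\zeta$. Then $\Phi_j(X)=0$ for $j>s$, and $\Phi_j(X)\in\C_r$ for all $j$. If $\Vert\sigma\Vert=r$, then $\Hom_K(\sigma,\Phi_j(X))=0$ unless $j=s$ and $\lambda(\sigma)=\lambda$. In that case it is isomorphic with $\Hom_{K_L}(\sigma_L,X)$, naturally in $X$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal M(X)$ is an increasing union of $(\fk,K_L)$--submodules with successive quotients
\[
U(\fk)\otimes_{U(\bar\fq\cap\fk)}\big(S^n(\fg/(\fk+\bar\fq))\otimes X\big),\qquad n=0,1,2,\dots
\]
Filtering by the eigenvalues of $\lambda$ makes the $n$-th quotient a finite extension of modules $M(F)$ as in Lemma \ref{kostant}, with $F$ a $K_L$--submodule of $S^n(\fu\cap\fp)\otimes X$. These contribute nothing in degrees $j>s$.

Suppose that one of them contributes in degree $j$ to the $K$--type $\sigma$ with highest weight $\mu$. Then $\xi(\eta)=w(\mu+\rho_{\fk})$ for a $K_L$--type $\eta$ of $F$ and some $w\in W_K$ of length $s-j$. In particular $\Vert\sigma\Vert=|\lambda(\xi(\eta))|$. The level condition gives
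\[
\langle\xi(\eta),\lambda\rangle=\langle\lambda+\rho(\fu\cap\fp),\lambda\rangle+c,
\]
with $c=0$ if $n=0$ and $c>0$ if $n>0$. By Lemma \ref{faces}(5), $\Vert\sigma\Vert\ge r$, and equality forces $n=0$ and $\lambda(\xi(\eta))=\lambda$. In the case of equality Lemma \ref{bijection} gives $w=1$ and $\eta=\sigma_L$. So for $\Vert\sigma\Vert\le r$ only the submodule $M(X)$ contributes, and Lemma \ref{kostant} gives the stated isomorphism.
\end{proof}

\begin{proposition}\label{induced}
Let $\lambda(\sigma)=\lambda$ and $X=P^L(\sigma_L)$. Then $\Phi_j(X)=0$ for $j\ne s$, and $\Phi_s(X)\cong\Delta(\sigma)$. Furthermore
\[
\Ext^n(\Delta(\sigma),V)=0\quad\text{for all }V\in\C_r,\ n>0 .
\]
\end{proposition}

\begin{proof}
Put $\mathfrak s=(\fl\cap\fk)\oplus\bar\fu$. Then $\mathcal M(X)=U(\fg)\otimes_{U(\mathfrak s)}\sigma_L$ and $\mathfrak s/(\bar\fq\cap\fk)\cong\bar\fu\cap\fp$. The relative Koszul complex \cite[\S9]{BGG1} is a finite resolution of $\mathcal M(X)$ by the $(\fg,K_L)$--modules
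\[
C_i=U(\fg)\otimes_{U(\bar\fq\cap\fk)}\big(\textstyle\bigwedge^i(\bar\fu\cap\fp)\otimes\sigma_L\big).
\]
By (\ref{trans}), $\Pi_j(C_i)=P(F_{ij})$, where $F_{ij}$ is a finite dimensional $K$--module to which Lemma \ref{kostant} applies.

For $i=0$ we get $F_{0s}=\sigma$, and $F_{0j}=0$ for $j\neq s$. Let $i>0$. The highest weight of a $K_L$--type in $\bigwedge^i(\bar\fu\cap\fp)\otimes\sigma_L$ has the form $\sigma_L+\gamma$, with $\gamma$ a weight of the exterior power. So each $K$--type of $F_{ij}$ has norm $|\lambda(\xi(\sigma_L)+\gamma)|$ for such a $\gamma$. By Lemma \ref{faces}(4) this norm is less than $r$.

Let $\mathcal X$ be the object of the derived category of $\C$ obtained by applying the derived Bernstein functor to $\mathcal M(X)$. Its homology modules are the $\Phi_j(X)$. The resolution gives a distinguished triangle
\[
P(\sigma)[s]\longrightarrow\mathcal X\longrightarrow\mathcal X'\longrightarrow ,
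\]
in which $\mathcal X'$ is a finite iterated extension of shifts of modules $P(\tau)$ with $\Vert\tau\Vert<r$. If $V\in\C_r$ there are no nonzero morphisms from $\mathcal X'$ to any shift of $V$. Therefore, naturally in $V\in\C_r$,
\begin{equation}\label{derived}
\Hom(\mathcal X,V[n])=\begin{cases}\Hom_K(\sigma,V)&n=s,\\0&n\ne s.\end{cases}
\end{equation}

By Lemma \ref{ktypes} the homology of $\mathcal X$ is nonzero, lies in $\C_r$, and vanishes above degree $s$. Let $j$ be the least degree in which it is nonzero. Truncation gives a nonzero morphism $\mathcal X\to\Phi_j(X)[j]$, so $j=s$ by (\ref{derived}). Thus $\mathcal X=\Phi_s(X)[s]$. Now (\ref{derived}) says that $\Phi_s(X)$ has no higher extensions with objects of $\C_r$, and that it represents the same functor on $\C_r$ as $\Delta(\sigma)$.
\end{proof}

\begin{theorem}\label{flat}
There is an isomorphism $B^L_\zeta\cong B_\lambda$ taking $e^L_{\sigma_L}$ to $e_\sigma$. In particular $B_\lambda$ is elementary, with basic idempotents the $e_\sigma$. For each $\tau$, the right $B_\lambda$--module $e_\tau H_re_\lambda$ and the left $B_\lambda$--module $e_\lambda H_re_\tau$ are finitely generated and projective. If $\lambda'\ne\lambda$ and $|\lambda'|=r$ then $e_{\lambda'}H_re_\lambda=0$.
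\end{theorem}

\begin{proof}
Write $B=B^L_\zeta$ and $X=\Delta^L_\zeta$. By Proposition \ref{central} and Lemma \ref{bijection}, $X$ is the direct sum of the $P^L(\sigma_L)$ with $\lambda(\sigma)=\lambda$. So $\Phi_s(X)\cong\Delta_\lambda$. The last assertion now follows from Lemma \ref{ktypes}. Functoriality gives a homomorphism $\varphi:B\to B_\lambda$ with $\varphi(e^L_{\sigma_L})=e_\sigma$.

The naturality in Lemma \ref{ktypes} shows that $B_\lambda=e_\lambda\Delta_\lambda$ is isomorphic with $e^L_\zeta X=B$ as a right $B$--module. So $\varphi$ is injective, $B_\lambda$ is right Noetherian, and $B_\lambda=b\,\varphi(B)$ for some $b$. Then $b$ has a right inverse, so it is a unit. Hence $\varphi(B)=b^{-1}B_\lambda=B_\lambda$.

For a left $B$--module $Y$ put $T_j(Y)=\Phi_j(X\otimes_BY)$. Since $X$ is flat over $B$ by Proposition \ref{central}, a short exact sequence of $B$--modules gives a long exact sequence of the $T_j$. These functors commute with direct sums. They vanish for $j>s$ by Lemma \ref{ktypes}, and they vanish on free modules for $j<s$ by Proposition \ref{induced}.

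Let $0\to Y'\to F\to Y\to0$ be exact with $F$ free. Then $T_j(Y)$ embeds in $T_{j-1}(Y')$ for $j<s$. Starting from $T_{-1}=0$ we conclude that $T_j=0$ for all $j<s$. So $T_s$ is exact and commutes with direct sums. It is therefore the tensor product with $T_s(B)=\Delta_\lambda$, and $\Delta_\lambda$ is flat.

The summand $e_\tau\Delta_\lambda$ is finitely generated over $\mathbf D$, which acts through $B_\lambda$. Being flat, it is projective. The anti-automorphism $t$ preserves $J_r$, and it carries $e_\lambda$ to a choice of $e_{\lambda^*}$, where $\lambda^*=\lambda(\sigma^*)$ for any $\sigma$ with $\lambda(\sigma)=\lambda$. The assertion about left modules follows from the one about right modules for $\lambda^*$.
\end{proof}

\section{The main theorem}

Let $\sigma,\tau\in\hat K$, $\lambda=\lambda(\sigma)$ and $r=|\lambda|$. By Theorem \ref{flat} the module $e_\lambda H_re_\tau$ is a direct sum of modules $B_\lambda e_{\sigma'}$ with $\lambda(\sigma')=\lambda$. Let $m(\tau,\sigma)$ be the number of summands $B_\lambda e_\sigma$. It is well defined, as one sees by reduction at the origin of the polynomial ring. Note that $m(\tau,\tau)=1$, and that $m(\tau,\sigma)=0$ for all other $\sigma$ with $\Vert\sigma\Vert\ge\Vert\tau\Vert$.

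\begin{theorem}\label{main}
1. Let $r=r_i$. Multiplication defines an isomorphism of bimodules
\[
\bigoplus_{|\lambda|=r}H_re_\lambda\otimes_{B_\lambda}e_\lambda H_r\longrightarrow J_{r_{i+1}}/J_{r_i}.
\]
Consequently the submodules $J_{r_i}P(\tau)$ form a finite filtration of $P(\tau)$, and
\[
J_{r_{i+1}}P(\tau)/J_{r_i}P(\tau)\cong\bigoplus_{\Vert\sigma\Vert=r_i}\Delta(\sigma)^{\oplus m(\tau,\sigma)}.
\]

2. For every $r$ the subcategory $\C_r$ is extension full in $\C$.
\end{theorem}

\begin{proof}
For $\sigma\in\hat K$ set $D(\sigma)=\Delta(\sigma^*)^\vee$, an object of $\C_{\Vert\sigma\Vert}$. By (\ref{dual}), (\ref{represent}) and Proposition \ref{induced}, if $V\in\C_{\Vert\sigma\Vert}$ then
\begin{equation}\label{co}
\Hom(V,D(\sigma))=\Hom_K(V,\sigma),\qquad\Ext^n(V,D(\sigma))=0\quad(n>0).
\end{equation}
It follows that
\begin{equation}\label{orth}
\Ext^n(\Delta(\sigma'),D(\sigma))=0\quad\text{for all }\sigma,\sigma'\text{ and all }n>0 .
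\end{equation}
Indeed, (\ref{co}) applies if $\Vert\sigma'\Vert\ge\Vert\sigma\Vert$, and Proposition \ref{induced} applies otherwise.

Fix $\tau$ and put $Q_i=H_{r_i}e_\tau$. Then $Q_0=P(\tau)$, and $Q_i=0$ if $r_i>\Vert\tau\Vert$. With $r=r_i$, consider the multiplication map
\[
f_i:\ E_i=\bigoplus_{|\lambda|=r}\Delta_\lambda\otimes_{B_\lambda}e_\lambda Q_i\longrightarrow Q_i .
\]
Its cokernel is $Q_{i+1}$, and $E_i$ is the direct sum of the $\Delta(\sigma)^{\oplus m(\tau,\sigma)}$ with $\Vert\sigma\Vert=r$. For part 1 we must show that $f_i$ is injective. We use descending induction on $i$, so we may assume that $Q_{i+1}$ has a finite filtration by modules $\Delta(\sigma')$.

By the last assertion of Theorem \ref{flat}, $f_i$ is bijective on the $K$--types of norm $r$. Suppose that $\ker f_i\ne0$, and let $\sigma$ be a $K$--type of least norm in it. Then $\Vert\sigma\Vert>r$, and $\Hom(\ker f_i,D(\sigma))\ne0$ by (\ref{co}). Also $\Hom(E_i,D(\sigma))=0$, because $E_i$ is generated by $K$--types of norm $r$. Hence $\Ext^1(\mathrm{im}f_i,D(\sigma))\neq0$. But there is an exact sequence
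\[
\Ext^1(Q_i,D(\sigma))\to\Ext^1(\mathrm{im}f_i,D(\sigma))\to\Ext^2(Q_{i+1},D(\sigma)).
\]
The first term vanishes, since $Q_i$ is projective in $\C_r$, and $\C_r$ contains $D(\sigma)$ and is closed under extensions. The last term vanishes by (\ref{orth}) and the inductive hypothesis. This contradiction proves part 1.

By part 1, $J_rP(\tau)$ is filtered by modules $\Delta(\sigma)$ with $\Vert\sigma\Vert<r$. If $V\in\C_r$, then (\ref{represent}) and Proposition \ref{induced} give $\Ext^n(J_rP(\tau),V)=0$ for all $n\ge0$. So $\Ext^n(H_re_\tau,V)=0$ for $n>0$. A resolution by direct sums of the modules $H_re_\tau$ therefore computes the extension groups both in $\C_r$ and in $\C$.
\end{proof}

For a left $B_\lambda$--module $Y$, with $r=|\lambda|$, define objects of $\C_r$ by
\[
\Delta(Y)=\Delta_\lambda\otimes_{B_\lambda}Y,\qquad\nabla(Y)=H\cdot\Hom_{B_\lambda}(e_\lambda H_r,Y).
\]
These are the left and right adjoints of the functor $V\mapsto e_\lambda V$ on $\C_r$. Both are exact by Theorem \ref{flat}. In both modules the part of norm $r$ is $e_\lambda\Delta(Y)=Y=e_\lambda\nabla(Y)$.

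\begin{corollary}\label{ext}
If $Y$ is a $B_\lambda$--module and $Y'$ is a $B_{\lambda'}$--module, then for all $n\ge0$
\[
\Ext^n(\Delta(Y),\nabla(Y'))=\begin{cases}\Ext^n_{B_\lambda}(Y,Y')&\lambda=\lambda',\\0&\lambda\ne\lambda'.\end{cases}
\]
\end{corollary}

\begin{proof}
Adjoint pairs of exact functors preserve extension groups. So by Theorem \ref{main}(2),
\[
\Ext^n(\Delta(Y),V)=\Ext^n_{B_\lambda}(Y,e_\lambda V),\qquad\Ext^n(V',\nabla(Y'))=\Ext^n_{B_{\lambda'}}(e_{\lambda'}V',Y')
\]
for $V\in\C_{|\lambda|}$ and $V'\in\C_{|\lambda'|}$. Use the first formula if $|\lambda|\le|\lambda'|$ and the second otherwise.
\end{proof}

The theorem also gives a semi-orthogonal decomposition.

\begin{corollary}
The functor $Y\mapsto\Delta(Y)$ embeds the bounded derived category of finitely generated $B_\lambda$--modules fully faithfully in that of finitely generated $(\fg,K)$--modules. The images generate. If $\lambda\ne\lambda'$ and $|\lambda|\le|\lambda'|$, there are no nonzero morphisms from the image for $\lambda$ to the image for $\lambda'$.
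\end{corollary}

\begin{proof}
For $|\lambda|\le|\lambda'|$ we have $R\Hom(\Delta_\lambda,\Delta_{\lambda'})=e_\lambda\Delta_{\lambda'}$. This is $B_\lambda$ if $\lambda=\lambda'$ and is $0$ otherwise. As $B_\lambda$ has finite global dimension, the first and last assertions follow. By Theorem \ref{main}(1) every finitely generated projective object of $\C$ is a finite extension of objects in the images, and $\C$ has finite global dimension.
\end{proof}

\section{The fibers and the reciprocity law}

Let $Y$ be a simple $B_\lambda$--module; it is finite dimensional. The modules $\Delta(Y)$ and $\nabla(Y)$ are admissible and have an infinitesimal character, so they have finite length. A proper submodule of $\Delta(Y)$ is killed by $e_\lambda$, and a nonzero submodule of $\nabla(Y)$ is not. Hence $\Delta(Y)$ has a unique irreducible quotient $V(Y)$, and this is the socle of $\nabla(Y)$. All other composition factors of either module have only $K$--types of norm greater than $|\lambda|$.

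Conversely, let $V$ be irreducible and let $\sigma$ be a $K$--type of least norm in $V$. Then $V=V(Y)$ with $Y=e_{\lambda(\sigma)}V$. Note also that $\Delta(Y)^\vee\cong\nabla(Y^*)$, where $Y^*$ is a $B_{\lambda^*}$--module by way of $t$.

The \emph{standard module} $I(V)$ of an irreducible $V$ is the module induced from tempered data, with parameter in the open positive chamber, that has $V$ as its unique irreducible quotient. The \emph{costandard module} $I(V^\vee)^\vee$ has the same composition factors. We use the following consequences of Vogan's classification \cite[\S\S6.5, 6.6]{V}. Here $r$ is the least norm of a $K$--type of $V$.

\begin{enumerate}
\item[(a)] All $K$--types in the kernel of $I(V)\to V$ have norm greater than $r$.
\item[(b)] The infinitesimal character $\chi$ of $V$ satisfies $|\mathrm{Re}\,\chi|\ge r$.
\item[(c)] There is a Harish-Chandra module $I_0$ with $I_0|_K\cong I(V)|_K$ whose infinitesimal character is real and of length $r$. (It is obtained by setting the continuous parameter equal to zero.)
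\end{enumerate}

If $V$ is admissible put $\EP_\sigma(V)=\sum_n(-1)^n\dim\Ext^n(\Delta(\sigma),V)$. Theorem \ref{main} gives
\begin{equation}\label{euler}
\dim\Hom_K(\tau,V)=\sum_\sigma m(\tau,\sigma)\,\EP_\sigma(V).
\end{equation}
This system is unitriangular. So the numbers $\EP_\sigma(V)$ and the $K$--multiplicities of $V$ determine each other.

\begin{proposition}\label{langlands}
If $Y$ is simple then $\Delta(Y)$ is the standard module of $V(Y)$, and $\nabla(Y)$ is its costandard module.
\end{proposition}

\begin{proof}
Let $Y$ be a $B_\lambda$--module, $r=|\lambda|$ and $I=I(V(Y))$. By (a), $I\in\C_r$ and $e_\lambda I=Y$. This subspace generates $I$, since $V(Y)$ is the only irreducible quotient. So there is a surjection $\Delta(Y)\to I$, and hence an injection $I^\vee\to\nabla(Y^*)$. It is enough to show that $\EP_\sigma$ takes the same value on these two modules for every $\sigma$.

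If $\Vert\sigma\Vert\le r$, both values equal the multiplicity of $\sigma$ in $V(Y)^\vee$, by Proposition \ref{induced}. Let $\Vert\sigma\Vert>r$. Then $\EP_\sigma(\nabla(Y^*))=0$ by Corollary \ref{ext}, and $\EP_\sigma(I^\vee)=\EP_\sigma(I_0^\vee)$ by (c). Let $\fm$ be the annihilator of $I_0^\vee$ in $Z(\fg)$. An irreducible quotient of $\Delta(\sigma)/\fm\Delta(\sigma)$ would lie in $\C_{\Vert\sigma\Vert}$ and have a real infinitesimal character of length $r$, contrary to (b). So this module is zero. By Nakayama's lemma the completion of $\Delta(\sigma)$ at $\fm$ is zero, and (\ref{base}) gives $\EP_\sigma(I_0^\vee)=0$.

This proves that $\Delta(Y)\cong I$. The assertion about $\nabla(Y)$ follows by duality.
\end{proof}

By \cite{V2}, an irreducible tempered representation with real infinitesimal character has exactly one lowest $K$--type, of multiplicity one. Each $\sigma\in\hat K$ arises in this way from exactly one such representation, which we denote by $\Theta(\sigma)$.

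\begin{corollary}\label{reciprocity}
The multiplicity $m(\tau,\sigma)$ of $\Delta(\sigma)$ in $U(\fg)\otimes_{U(\fk)}\tau$ equals the multiplicity of $\tau$ in $\Theta(\sigma)$.
\end{corollary}

\begin{proof}
A tempered module is its own costandard module. So $\Theta(\sigma)=\nabla(Y)$, where $Y=e_\sigma Y$ is one dimensional. By Corollary \ref{ext}, $\EP_{\sigma'}(\Theta(\sigma))$ is $1$ if $\sigma'=\sigma$ and is $0$ otherwise. Now apply (\ref{euler}).
\end{proof}

For example, let $G=SL(2,\mathbb R)$ and let $n>0$ be even. The layers of $P(n)$ are the universal spherical module $P(0)$ and the discrete series with lowest $K$--types $2,4,\dots,n$, each occurring once.

\section{Modules of finite length}

Fix a maximal ideal $\fm$ of $Z(\fg)$. We use the notation of Appendix \ref{completion}: a hat denotes completion at $\fm$, and $\B$ is the category of finitely generated $\hat H$--modules. Its objects of finite length are the Harish-Chandra modules killed by a power of $\fm$. In this section $Y$ and $Y'$ denote simple modules over the algebras $B_\lambda$ that are killed by $\fm$. Up to isomorphism there are finitely many of them.

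The algebras $\hat B_\lambda$ and the endomorphism algebras of objects of $\B$ are finite over a complete local ring. So projective covers exist, and indecomposable projectives are projective covers of simple modules. Let $\tilde Y$ be the projective cover of $Y$ over $\hat B_\lambda$, and put
\[
\tilde\Delta(Y)=\hat\Delta_\lambda\otimes_{\hat B_\lambda}\tilde Y .
\]
Since $\tilde Y$ is a summand of $\hat B_\lambda$, Corollary \ref{ext} and (\ref{base}) give
\begin{equation}\label{local}
\Ext^n_{\hat H}(\tilde\Delta(Y),\nabla(Y'))=\begin{cases}\mathbb C&n=0\text{ and }Y\cong Y',\\0&\text{otherwise.}\end{cases}
\end{equation}

Say that $V(Y)$ and $V(Y')$ are in the same \emph{packet} if $Y$ and $Y'$ are modules over the same $B_\lambda$ with the same central character. For $SL(2,\mathbb R)$ the only packet with more than one member consists of the two limits of discrete series.

\begin{definition}
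A set $\Sigma$ of irreducible modules killed by $\fm$ is \emph{closed} if it is a union of packets and contains, with each $V$, all composition factors of $I(V)$. We denote by $\HC_\Sigma$ the category of modules of finite length with all composition factors in $\Sigma$.
\end{definition}

\begin{theorem}\label{blocks}
1. Let $V$ be irreducible and killed by $\fm$. Its projective cover in $\B$ has a finite filtration by modules $\tilde\Delta(Y)$. The number of times $\tilde\Delta(Y)$ occurs equals the multiplicity of $V$ in the standard module $I(V(Y))$.

2. If $\Sigma$ is closed then $\HC_\Sigma$ is extension full in $\C$, and in the category of Harish-Chandra modules.
\end{theorem}

\begin{proof}
Completion is exact. So by Theorems \ref{main} and \ref{flat}, the ideals $J_r$ filter any projective $P\in\B$ with layers that are direct sums of modules $\hat\Delta_\lambda\otimes_{\hat B_\lambda}Y_0$, with $Y_0$ finitely generated and projective. Hence $P$ has a finite filtration by modules $\tilde\Delta(Y)$. By (\ref{local}), $\tilde\Delta(Y)$ occurs $\dim\Hom_{\hat H}(P,\nabla(Y))$ times. If $P$ is the projective cover of $V$, this number is the multiplicity of $V$ in $\nabla(Y)$. Part 1 follows from Proposition \ref{langlands}.

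For part 2, call $\tilde\Delta(Y)$ \emph{inner} if $V(Y)\in\Sigma$ and \emph{outer} otherwise. Let $\B_\Sigma$ be as in Appendix \ref{completion}. As $\tilde Y$ is indecomposable, all composition factors of $\tilde Y/\fm\tilde Y$ have the central character of $Y$. Since $\Sigma$ is closed, every inner module therefore lies in $\B_\Sigma$.

We claim that if $\tilde\Delta(Y)$ is outer then
\begin{equation}\label{outer}
\Ext^n_{\hat H}(\tilde\Delta(Y),V)=0\quad\text{for all }V\in\B_\Sigma,\ n\ge0 .
\end{equation}
By Lemma \ref{complete}(2) we may assume that $V=V(Y')\in\Sigma$. The composition factors of $\nabla(Y')/V(Y')$ lie in $\Sigma$, and their lowest $K$--types have larger norm than those of $V(Y')$. As $\Sigma$ is finite, the claim follows from (\ref{local}) by descending induction on this norm.

Let $P\in\B$ be projective, filtered as in part 1. By (\ref{outer}), whenever an outer layer lies directly above an inner one the extension splits, and the two may be interchanged. So there is an exact sequence
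\[
0\to P'\to P\to P''\to0
\]
in which $P'$ has only outer layers and $P''\in\B_\Sigma$. By (\ref{outer}), $\Ext^n_{\hat H}(P'',V)=\Ext^n_{\hat H}(P,V)$ for all $V\in\B_\Sigma$ and $n\ge0$. Thus the modules $P''$ are projective in $\B_\Sigma$, every object of $\B_\Sigma$ is a quotient of one of them, and they have no higher extensions over $\hat H$ with objects of $\B_\Sigma$. Hence $\B_\Sigma$ is extension full among $\hat H$--modules.

Lemma \ref{complete}(1) and (\ref{base}) now show that $\HC_\Sigma$ is extension full in $\C$. The same holds when $\Sigma$ consists of all irreducible modules killed by $\fm$, and this gives the last assertion.
\end{proof}

In the regular case, which includes the infinitesimal character of the trivial representation, the statement simplifies.

\begin{proposition}
Suppose that $\fm$ is regular. Then every packet has one member, so the closed sets are the initial segments of the Bruhat order. The algebra $\End_{\hat H}(\tilde\Delta(Y))$ is a formal power series ring, $\tilde\Delta(Y)$ is flat over it, and the special fiber is $I(V(Y))$.
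\end{proposition}

\begin{proof}
Identify $B_\lambda$ with $B^L_\zeta$. Then $Y$ is a module over a factor $S(\fa)^{W^0_\delta}\rtimes R_\delta$ attached to a principal series of $L$, and its central character is an orbit $W_\delta\nu$. The center $Z(\fg)$ acts on $\mathcal M(X)$, and hence on $\Phi_s(X)$, through the Harish-Chandra homomorphism to $Z(\fl)$. So the infinitesimal characters of $V(Y)$ and of $I^L(\delta,\nu)$ differ by $\rho(\fu)$, and the latter is regular for $\fl$.

Let $w\in W_\delta$ fix $\nu$. It has a representative that normalizes a maximal torus of $M$ and a positive system for it. This representative fixes the highest weight of $\delta$, so it fixes the regular parameter of $I^L(\delta,\nu)$. As $L$ is connected, $w=1$. Thus $W_\delta$ acts freely on the orbit of $\nu$, and the completion of the factor at this orbit is a full matrix algebra over a power series ring in $\dim\fa$ variables. The assertions follow from Theorem \ref{flat} and Proposition \ref{langlands}.
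\end{proof}

\section*{Appendices}
\appendix

\section{The polytope $\Omega$}\label{convex}

In this appendix $\lambda$ is any element of $i\ft_o^*$, and $\fl,\fu,\bar\fu$ are attached to it as in Section 3. A point $z\in\Omega$ is the nearest point to $z+\lambda$ if and only if it maximizes $\langle\cdot,\lambda\rangle$ on $\Omega$. The set of such maximizers is $\rho(\fu\cap\fp)+\Omega^L$.

\begin{lemma}\label{faces}
1. $\lambda(w\xi)=w\lambda(\xi)$ for $w\in W_K$, and $\lambda(-\xi)=-\lambda(\xi)$.

2. If $\alpha$ is a root of $\fk$ and $\langle\lambda(\xi),\alpha\rangle>0$, then $\langle\xi,\alpha\rangle>0$. In particular $\lambda(\xi)$ is dominant if $\xi$ is.

3. $\lambda(\xi)=\lambda$ if and only if $\xi\in\lambda+\rho(\fu\cap\fp)+\Omega^L$.

4. If $\lambda(\xi)=\lambda$ and $\gamma$ is a weight of $\bigwedge^i(\bar\fu\cap\fp)$ with $i>0$, then $|\lambda(\xi+\gamma)|<|\lambda|$.

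5. If $\langle\xi,\lambda\rangle=\langle\lambda+\rho(\fu\cap\fp),\lambda\rangle+c$ with $c\ge0$, then $|\lambda(\xi)|\ge|\lambda|$. Equality implies that $c=0$ and $\lambda(\xi)=\lambda$.
\end{lemma}

\begin{proof}
Part 1 holds because $\Omega$ is stable under $W_K$ and $-1$. Part 3 is the remark above.

The nearest point map does not increase distances, so $\langle\lambda(\xi)-\lambda(\xi'),\xi-\xi'\rangle\ge0$. Taking $\xi'=s_\alpha\xi$ gives $\langle\lambda(\xi),\alpha\rangle\langle\xi,\alpha\rangle\ge0$. If $\langle\xi,\alpha\rangle=0$, then $s_\alpha$ fixes $\lambda(\xi)$ by part 1. This proves part 2.

In part 4, write $\xi=\lambda+z$. Adding $\gamma$ to $z$ replaces some of the terms $\beta/2$ of $\rho(\fu\cap\fp)$ by $-\beta/2$. So $z+\gamma\in\Omega$, and $|\lambda(\xi+\gamma)|\le|\lambda|$. Equality would make $z+\gamma$ the nearest point to $\xi+\gamma$, hence a maximizer of $\langle\cdot,\lambda\rangle$. This is impossible because $\langle\gamma,\lambda\rangle<0$.

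In part 5, $\xi-\lambda(\xi)\in\Omega$ gives $\langle\lambda(\xi),\lambda\rangle\ge|\lambda|^2+c$. Now use the Cauchy--Schwarz inequality.
\end{proof}

The nonzero weights of $T$ on $\fg$ form a root system whose Weyl group preserves their multiplicities. Given $\sigma$ with highest weight $\mu$, choose a closed chamber $C$ for this system that contains $\mu+2\rho_{\fk}$. Let $\rho$ be the corresponding half sum, with multiplicities. Vogan's parameter of $\sigma$ is the point of $C$ nearest to $\mu+2\rho_{\fk}-\rho$; see \cite{Ca} and \cite[\S2]{SRV}.

\begin{lemma}
Vogan's parameter of $\sigma$ is $\lambda(\sigma)$.
\end{lemma}

\begin{proof}
For a $T$--module $E$ put $h_E(x)=\frac14\sum|\langle\beta,x\rangle|$, the sum running over the weights of $E$. Then $h_{\fp}$ is the support function of $\Omega$. So $\lambda(\sigma)$ is the unique maximizer of
\[
f(x)=\langle\mu+\rho_{\fk},x\rangle-h_{\fp}(x)-\tfrac12|x|^2 .
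\]
For $x\in C$ we have $f(x)=\langle\mu+2\rho_{\fk}-\rho,x\rangle-\frac12|x|^2$. So Vogan's parameter is the maximizer of $f$ on $C$, and it suffices to show that $\lambda(\sigma)\in C$.

The dominant chamber of $\fk$ contains $C$ and $\lambda(\sigma)$. On it
\[
f(x)=\langle\mu+2\rho_{\fk},x\rangle-h_{\fg}(x)-\tfrac12|x|^2 .
\]
Replacing $x$ by its Weyl conjugate in $C$ does not decrease the first term and does not change the others. By uniqueness of the maximizer, $\lambda(\sigma)\in C$.
\end{proof}

\section{The Bernstein functors}\label{bernstein}

Let $\Pi_j$ be the left derived functors of the Bernstein functor from $(\fg,K_L)$--modules to $(\fg,K)$--modules. Let $\Pi^{\fk}_j$ be the corresponding functors for $\fk$. The following facts are in \cite[Chapters II and III]{KV}. The functors commute with direct limits and with the action of $Z(\fg)$. There are natural isomorphisms
\[
\Hom_K(\sigma,\Pi_jX)\cong H_j(\fk,K_L;\sigma^*\otimes X),
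\]
and likewise for $\Pi_j^{\fk}$. The functor $U(\fg)\otimes_{U(\fk)}-$ is exact and preserves projectives, so induction in stages gives
\begin{equation}\label{trans}
\Pi_j(U(\fg)\otimes_{U(\fk)}X)\cong P(\Pi^{\fk}_jX)
\end{equation}
for every $(\fk,K_L)$--module $X$.

\begin{lemma}\label{kostant}
Let $F$ be a $K_L$--module, let $\bar\fu\cap\fk$ act on it by zero, and put $M(F)=U(\fk)\otimes_{U(\bar\fq\cap\fk)}F$. If $\sigma$ has highest weight $\mu$ then, naturally in $F$,
\[
H_j(\fk,K_L;\sigma^*\otimes M(F))\cong\bigoplus_\eta\Hom_{K_L}(\eta,F).
\]
The sum is over the $K_L$--types $\eta$ such that $\xi(\eta)=w(\mu+\rho_{\fk})$ for some $w\in W_K$ of length $s-j$.
\end{lemma}

\begin{proof}
By Shapiro's lemma the left side is $\Hom_{K_L}(H^j(\bar\fu\cap\fk,\sigma),F)$. By Poincar\'e duality,
\[
H^j(\bar\fu\cap\fk,\sigma)\cong H_{s-j}(\bar\fu\cap\fk,\sigma)\otimes\textstyle\bigwedge^s(\fu\cap\fk).
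\]
By Kostant's theorem the first factor is the sum of the $K_L$--types $w(\mu+\rho_{\fk})-\rho_{\fk}$, where $w$ has length $s-j$ and this weight is dominant for $\fl\cap\fk$.
\end{proof}

\section{Completion at an infinitesimal character}\label{completion}

Let $\hat Z$ be the completion of $Z(\fg)$ at a maximal ideal $\fm$. For a module or algebra $X$ over $Z(\fg)$ put $\hat X=\hat Z\otimes_{Z(\fg)}X$. Since $\hat Z$ is flat,
\begin{equation}\label{base}
\Ext^n_{\hat H}(\hat X,V)=\Ext^n(X,V)
\end{equation}
if $X\in\C$ and $V$ is killed by a power of $\fm$.

Let $\B$ be the category of finitely generated nondegenerate $\hat H$--modules. Its objects are finitely generated over the Noetherian ring $\hat Z\otimes_{\mathbb C}U(\fg)$, so the Artin--Rees lemma holds in $\B$ for the central ideal $\fm$. By Theorem \ref{free} their $K$--isotypic components are finitely generated over $\hat Z$. If $X\in\B$ then $X/\fm^kX$ has finite length.

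Let $\Sigma$ be a set of irreducible modules killed by $\fm$. Let $\B_\Sigma$ consist of the $X\in\B$ with $X/\fm X\in\HC_\Sigma$. For such $X$ all the $X/\fm^kX$ lie in $\HC_\Sigma$. By the Artin--Rees lemma, $\B_\Sigma$ is closed under subquotients and extensions.

\begin{lemma}\label{complete}
1. $\HC_\Sigma$ is extension full in $\B_\Sigma$.

2. Let $X\in\B$ have finite projective dimension. If $\Ext^n_{\hat H}(X,V)=0$ for all $n\ge0$ and all $V\in\Sigma$, then the same is true for all $V\in\B_\Sigma$.
\end{lemma}

\begin{proof}
Let $V$ be a submodule of finite length of $X\in\B_\Sigma$. By the Artin--Rees lemma, $V$ maps injectively to $X/\fm^kX\in\HC_\Sigma$ for large $k$. This is the hypothesis of \cite[Proposition 1.7.11]{KS}, which says that the derived category of $\HC_\Sigma$ then embeds fully faithfully in that of $\B_\Sigma$. This proves part 1.

For part 2, $R\Hom_{\hat H}(X,V)$ is a bounded complex of finitely generated $\hat Z$--modules. Let $\mathcal K$ be the Koszul complex on a set of generators of $\fm$. The homology of $\mathcal K\otimes V$ lies in $\HC_\Sigma$. So
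\[
\mathcal K\otimes R\Hom_{\hat H}(X,V)=R\Hom_{\hat H}(X,\mathcal K\otimes V)
\]
is acyclic. By Nakayama's lemma $R\Hom_{\hat H}(X,V)$ is acyclic.
\end{proof}

\end{document}
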